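# Diffusion, annihilation and nucleation of interfaces in the stochastic Allen–Cahn equation: scaling limit and spectral gap on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low-temperature limit of the one-dimensional stochastic Allen–Cahn equation on the exponentially large scales where interfaces diffuse, annihilate and nucleate. The limit is the continuum noisy voter model: annihilating Brownian motions with pair creation. We also show that the spectral gap on the whole line at temperature $\varepsilon$ is $(48/\pi+o(1))e^{-4\sqrt2/(3\varepsilon)}$.

## 1. Results

Let $\xi$ be space-time white noise and consider
$$\partial_tu=\partial_x^2u-V'(u)+\sqrt{2\varepsilon}\,\xi,\qquad V(u)=\tfrac14(1-u^2)^2.\tag{1}$$
This is the equation of Katsoulakis, Kossioris and Lakkis [KKL], with length measured in units of their interface width $\epsilon$ and with $2\varepsilon=\epsilon^{1+2\gamma}$. Their only benchmark was the Brownian motion of a single interface, so they discarded every simulated path on which a new interface nucleated. We prove the limit theorem that includes nucleation.

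### Previous results

* One interface converges to a diffusion on scales polynomial in $1/\varepsilon$ [Fu, BDP, BBDP, XZZ].
* Finitely many interfaces converge to annihilating Brownian motions when the noise is too weak to nucleate [We].
* On exponential scales the invariant measure is understood [OWW], and its interfaces are asymptotically Poisson [BBD]. The dynamics on these scales is posed as an open question in [XZZ, §1].
* Sharp Eyring–Kramers laws are known on intervals of fixed length, for transition times [BG, Ba] and for the spectral gap [BD].

The picture of diffusion, annihilation and nucleation was derived formally and numerically in [HL, FV, FKV]. The expected limit process was constructed in [FINR]. To my knowledge, neither convergence to it nor the asymptotics of the infinite-volume gap has been proved before.

### Statements

Put $q(x)=\tanh(x/\sqrt2)$, $k=q'(0)=1/\sqrt2$, $S=\int q'^2=2\sqrt2/3$, and
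$$\rho=\Big(\frac{8\sqrt2}{\pi\varepsilon}\Big)^{1/2}e^{-S/\varepsilon},\qquad \ell=\frac1{2\rho},\qquad \tau=\frac{S\ell^2}{\varepsilon}=\frac{\pi}{48}e^{2S/\varepsilon}.$$
A *spin configuration* is a $\pm1$-valued function with locally finitely many jumps, called *walls*. The two-colour *continuum noisy voter model* $(\sigma_T)$ of [FINR] is the Markov process with
$$\mathbb E\prod_{i=1}^n\sigma_T(X_i)=\mathbb E\Big[e^{-\int_0^T|A_s|ds}\prod_{X\in A_T}\sigma_0(X)\Big].\tag{2}$$
Here $A_s$ is a system of annihilating Brownian motions, each with generator $\partial_X^2$, started from $X_1<\dots<X_n$. The walls of $\sigma_T$ are themselves such annihilating Brownian motions, and they are created in pairs. In equilibrium they form a Poisson process of intensity $1/2$.

Let $\mu_\infty$ be the invariant Gibbs measure of (1) on $\mathbb R$.

**Theorem 1.** *Let $u$ solve (1) on $\mathbb R$, and assume one of the following.*

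*(a) $u(0,\cdot)$ is deterministic, continuous and bounded uniformly in $\varepsilon$, and $u(0,\ell\,\cdot)$ converges to a spin configuration $\sigma_0$, locally uniformly off its walls.*

*(b) $u(0,\cdot)$ has law $\mu_\infty$, and $\sigma_0$ is in equilibrium.*

*Then for all $0<T_1<\dots<T_j$, the vector $(u(\tau T_i,\ell\,\cdot))_{i\le j}$ converges in law to $(\sigma_{T_i})_{i\le j}$ in $L^1_{\rm loc}(\mathbb R)^j$ as $\varepsilon\to0$.*

Write $D$ for the $L^2$-gradient. Let $\lambda_\varepsilon$ be the infimum of $\varepsilon\mu_\infty(\|DF\|^2)/\mathrm{Var}_{\mu_\infty}F$ over smooth cylinder functions. By [KR], this is the spectral gap of (1) in $L^2(\mu_\infty)$.

**Theorem 2.** *As $\varepsilon\to0$,*
$$\lambda_\varepsilon=\Big(\frac{48}{\pi}+o(1)\Big)e^{-4\sqrt2/(3\varepsilon)}.$$

The exponent is twice the kink energy, as predicted for the nucleation rate in [HL].

### Method

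We do not track interfaces along trajectories. We write the Gibbs measure as an approximate mixture of single-well measures indexed by a hidden spin configuration (§4). We then estimate the Dirichlet energy needed to move a hidden wall or to delete a pair (§5). A variational argument in the spirit of Mosco convergence identifies the generator (§6), and nucleation appears as a boundary term in an integration by parts. Monotonicity then gives both theorems (§§7–8).

## 2. Conventions and standard tools

Set $R=\varepsilon^{-2}$. *Negligible* means $O(e^{-cR})$, which is smaller than every power of $1/\ell$. We write "poly" for a quantity bounded by a power of $1/\varepsilon$. Constants and $o(1)$ terms are uniform in all boundary values.

On a bounded interval with Dirichlet data, the Gibbs measure $\mu$ is the Brownian bridge of variance $\varepsilon$ per unit length, weighted by $e^{-\int V(u)/\varepsilon}$. We use the following facts [DZ, Wa, MW]. They persist, by approximation, when a convex Lipschitz penalty is added to $V$ on a subinterval.

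**(T1)** The semigroup $P_t$ is symmetric in $L^2(\mu)$, with Dirichlet form $\varepsilon\mu(\|DF\|^2)$. Smooth cylinder functions are a core. We put
$$\mathcal E(F)=S\ell^2\mu(\|DF\|^2),\qquad |||F|||^2=\|F\|_\infty^2+\mathcal E(F).$$
Thus $\mathcal E$ is the form of $P_{\tau T}$.

**(T2)** The comparison principle holds, and $\mu$ satisfies the FKG inequality. For two solutions with the same noise, $w=(u-v)_+$ satisfies $\partial_tw\le w''+w-w^3/4$. Hence $w\le C$ at distance $\ge1$ from the part of the parabolic boundary where $w\neq0$.

**(T3)** The Harnack inequalities hold:
$$(P_1F(u))^2\le e^{C\|u-v\|^2/\varepsilon}P_1F^2(v),\qquad \mathrm{Ent}(\delta_uP_1\,|\,\delta_vP_1)\le C\|u-v\|^2/\varepsilon.$$
With (T2), this makes $P_2$ bounded from $L^2$ to $L^\infty$, and hence compact on $L^2$.

**(T4)** Local supremum and Hölder norms of solutions are controlled by those of the stochastic convolution, which have Gaussian tails on the scale $\sqrt\varepsilon$.

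## 3. Ground states

Let $U(y)=V(y)+y_-$, where $y_-=\max(-y,0)$. This potential decreases on $(-\infty,1)$ and increases on $(1,\infty)$. Let $\psi>0$ be the normalized ground state of $-\frac{\varepsilon^2}2\partial^2+U$, with eigenvalue $E$. Put
$$b=\varepsilon\psi'/\psi,\qquad b_0(y)=\mathrm{sign}(1-y)\sqrt{2U(y)},\qquad d(y)=\int_y^1b_0.$$
Then $\varepsilon b'+b^2=2(U-E)$. Let $Y$ solve $dY=b(Y)\,dx+\sqrt\varepsilon\,dB$, and put $J(x)=\exp\int_0^xb'(Y)$. *Clipping* means truncation to $[-2,2]$.

**Lemma 1.**

(a) We have $b'\le-c\varepsilon$ and $k\psi(0)^2\sim\rho$. Locally uniformly, $b=b_0+O(\varepsilon)$ and $b'=O(1)$. Also $b'\to b_0'$ locally uniformly off $0$.

(b) The following hold uniformly in $Y(0)$. After clipping, $Y$ stays $o(1)$-close in probability to the solution of $y'=b_0(y)$ for $x\le$ poly. Off a negligible event, $\int_0^{R/100}Y_+\ge cR$. Finally, $J\le1$ and $\mathbb EJ(x)\le Ce^{-cx}$.

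(c) Over distances at least $R/100$, the transition density of $Y$ relative to $\psi^2dy$ is $1+$ negligible, uniformly on $\mathbb R^2$.

(d) Let $\kappa$ be smooth, even, positive on some $(-n_0,n_0)$ and zero elsewhere. There are $\delta_1,c>0$ such that stationary $Y$ satisfies $\mathbb P(\kappa*Y(0)\le2\delta_1)\le e^{-(S+c)/\varepsilon}$.

*Proof.* (a) The WKB expansion at a nondegenerate well [DS] gives $E=\varepsilon/\sqrt2+O(\varepsilon^2)$, a gap of at least $c\varepsilon$ above $E$, and
$$\psi(y)=\Big(\frac{\sqrt2}{\pi\varepsilon}\Big)^{1/4}\frac{2+O(\varepsilon)}{1+y}\,e^{-d(y)/\varepsilon}$$
locally uniformly on $(0,\infty)$, with derivatives. Differentiating the Riccati equation gives
$$\psi^2b'(y)=\frac2\varepsilon\int_{-\infty}^yU'\psi^2=-\frac2\varepsilon\int_y^\infty U'\psi^2<0.\tag{3}$$
So $b$ decreases and $b^2\ge2(U-E)$.

On $(-\infty,\frac12]$ we have $b\ge c$, so (3) shows that $b'$ is locally bounded. Hence $b=b_0+O(\varepsilon)$ there. Laplace's method in (3) gives the convergence of $b'$, and $b'\le-c\varepsilon$ on bounded sets. The WKB formula therefore extends to $y=0$, which gives $k\psi(0)^2\sim\rho$.

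If $b'(y)\ge-1$ at some $y\ge3$, then $\varepsilon b''=2U'-2bb'\ge1$ from there on, contradicting $b'<0$. The same argument applies for $y\le-3$.

(b) Since $b$ decreases, $Y$ differs from the solution of $y'=b(y)$ by at most $2\sqrt\varepsilon\sup|B|$. That solution comes down from infinity, because $|b|\ge cy^2$ for large $|y|$. The first claim follows by restarting on blocks of fixed length.

On a long enough block, from any starting point, $Y$ spends a unit of length in $[\frac12,2]$ with probability $1-o(1)$. There $b'\le-c$. The Markov property gives the other claims.

(c) We use the argument of [RW]. It applies to any drift that is a bounded perturbation of a decreasing one, is confining as in (b), and has an invariant law concentrated on $[-2,2]$. A Girsanov coupling gives
$$(\mathbb E_yf(Y_t))^2\le \mathbb E_zf^2(Y_t)\,\exp\big((C+|y-z|/t)^2t/\varepsilon\big).$$
Integrate over $z\in[-2,2]$, and use $|Y(1)|\le C+C\sqrt\varepsilon\sup_{[0,1]}|B|$. For a large fixed $t$, the $L^2\to L^\infty$ norm of the semigroup at $t+1$ is at most $e^{C/\varepsilon}$. By the gap, the density at distance $x$ is $1+O(e^{C/\varepsilon-cx})$.

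(d) By Schilder's theorem, $Y$ on $[-n_0,n_0]$ has rate function
$$I(\gamma)=d(\gamma(-n_0))+d(\gamma(n_0))+\int\big(\tfrac12\gamma'^2+U(\gamma)\big)\ \ge\ 2d(\min\gamma).$$
If $\kappa*\gamma(0)\le0$, then $\min\gamma<0$ or $\gamma\equiv0$. In both cases $I(\gamma)>2d(0)=S$. Compactness of the level sets finishes the proof. ∎

Define
$$\zeta=\int\psi(y)\psi(-y)\,dy,\qquad p(y)=\frac{\psi(y)\psi(-y)}\zeta,\qquad \alpha(y)=\frac{b(y)+b(-y)}2.$$
The density $p$ is even and log-concave, and $\varepsilon(\log p)'=-y/k+O(\varepsilon+y^2)$ near $0$. So $y/\sqrt\varepsilon$ has uniformly exponential tails under $p$, and
$$\zeta\sim\psi(0)^2\sqrt{2\pi k\varepsilon},\qquad \omega:=\zeta/\rho\sim\sqrt{2\pi\varepsilon/k}.\tag{4}$$
The Riccati equation gives
$$(\alpha p)'=-yp/\varepsilon,\qquad 2\alpha b+\varepsilon\alpha'=2\alpha^2-y.\tag{5}$$
The first identity shows that $\alpha>0$, so $\psi(-y)/\psi(y)$ decreases. It also shows that $\alpha\le C$, because $\varepsilon(\log p)'\le-cy^2$ for $y\ge3$.

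Now let $\varphi_0,\varphi_1$ be the first two normalized eigenfunctions for $V$, positive on $(0,\infty)$, with eigenvalues $E_0,E_1$. The measure $\mu_\infty$ is the law of the stationary diffusion with drift $\varepsilon\varphi_0'/\varphi_0$. Let $\mathcal K_x(y,z)$ be the Feynman–Kac kernel with weight $e^{-\int_0^x(V-E)/\varepsilon}$. Put $\psi^*(y)=\psi(y)+\psi(-y)$.

**Lemma 2.** We have $E-E_0\sim E_1-E\sim\varepsilon\rho$ and, uniformly on $\mathbb R$,
$$\sqrt2\,\varphi_j(y)=\psi(y)+(-1)^j\psi(-y)+o(\psi^*(y)).$$
For fixed $K$, uniformly in $y,z$ and $R\le x\le K\ell$,
$$\mathcal K_x(y,z)=\sum_{s,s'=\pm1}\psi(sy)\psi(s'z)\big(c_{ss'}(\rho x)+o(1)\big),\tag{6}$$
where $c_{ss'}=\cosh$ if $s=s'$, and $c_{ss'}=\sinh$ otherwise.

*Proof.* By standard semiclassics [DS], $|E-E_j|\le e^{-c/\varepsilon}$, the $\varphi_j$ concentrate at $\pm1$, and the rest of the spectrum lies above $E+c\varepsilon$. On $[0,\infty)$, the ratio $g=\sqrt2\varphi_j/\psi$ solves
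$$-g'(y)=\frac{2(E-E_j)}{\varepsilon^2\psi(y)^2}\int_y^\infty\psi^2g.$$
For small fixed $\eta$ we have $\int_{1-\eta}^\infty\psi^{-2}(y)\int_y^\infty\psi^2\le e^{c/2\varepsilon}$. Iterating this Volterra equation produces a bounded solution, which is $g$ up to a constant by uniqueness of the $L^2$ solution. Thus $g=1+o(1)$ on $[1-\eta,\infty)$.

Put $\theta=(E-E_j)/(\varepsilon\rho)$. Integrating further by Laplace's method gives, uniformly for $y\ge0$,
$$g(y)=1+\theta e^{-2ky/\varepsilon}+o(1+|\theta|),\qquad g'(0)\sim-2k\theta/\varepsilon.$$
For $j=1$, the condition $g(0)=0$ gives $\theta\to-1$. For $j=0$, the condition $\varepsilon g'(0)=-b(0)g(0)$ gives $\theta\to1$. Also $\psi(-y)/\psi(y)=e^{-2ky/\varepsilon}+o(1)$ uniformly for $y\ge0$. This proves the first two claims.

For $j=0$ the function $\varepsilon g'/g$ is bounded, so the argument of Lemma 1(c) applies to the drift $\varepsilon\varphi_0'/\varphi_0$. Higher eigenfunctions therefore contribute a negligible multiple of $\varphi_0(y)\varphi_0(z)$ to $\mathcal K_x$. This gives (6). ∎

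## 4. Hidden walls

Fix $K>0$ and put $L=K\ell$. Let $\mu$ be the Gibbs measure on $[0,L]$ with arbitrary boundary values $a,a'$. For a spin configuration $\sigma$ on $[0,K]$, with walls $X_1<\dots<X_n$, put $x_i=\ell X_i$ and
$$h_\sigma(u)=\exp\Big(-\frac1\varepsilon\int_0^L\big(\sigma(x/\ell)u(x)\big)_-dx\Big),\qquad \nu_\sigma=\frac{h_\sigma\mu}{\mu(h_\sigma)}.$$
Under $\nu_\sigma$ the potential is $U(\sigma u)$. Define a probability measure on configurations by
$$m(d\sigma)=Z^{-1}\psi(\sigma(0)a)\,\psi(\sigma(K)a')\,2^{-n}dX_1\cdots dX_n .$$
By (6), $Z\sim\mathcal K_L(a,a')\asymp\psi^*(a)\psi^*(a')$. Let $m^\leftarrow$ be given by the same formula, with the same $Z$, but with $a$ replaced by $-a$. Define $m^\rightarrow$ likewise with $-a'$. Both have bounded mass.

Let $r=R/\ell$. Let $\Omega$ be the set of configurations with at most $N$ walls, at distance at least $r$ from each other and from $0$ and $K$. We prove each estimate for fixed $N$. We then let $N\to\infty$ slowly enough to preserve the estimates, so that $m(\Omega)\to1$.

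Lemma 1(c) describes $\nu_\sigma$ for $\sigma\in\Omega$, up to a factor $1+$ negligible. If we remove boundedly many wall-free intervals of length at least $R/100$, the remaining pieces are independent. Their laws are as follows.

* On a piece with no wall, $\sigma u$ is a copy of $Y$. It is stationary, or starts from the boundary value if the piece touches an end.
* Around a wall from $-$ to $+$, the value $y=u(x_i)$ has density $p$. Given $y$, the paths $u(x_i+\cdot)$ and $-u(x_i-\cdot)$ are independent copies of $Y$ started at $y$ and $-y$.

In particular, $u(x_i+\cdot)$ is uniformly $o(1)$-close to $\pm q$ on $[-R/2,R/2]$, in probability. Also
$$\mu(h_\sigma)\sim Z^{-1}\psi(\sigma(0)a)\,\psi(\sigma(K)a')\,\zeta^n.\tag{7}$$

**Lemma 3.** Write $\int_\Omega\nu_\sigma\,m(d\sigma)=W\mu$. Then $\sup_{\sigma\in\Omega}\nu_\sigma((W-1)_+^2)\to0$ and $\mu|W-1|\to0$.

*Proof.* By (4) and (7),
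$$W\sim\sum_{n,\ \sigma'(0)}\omega^{-n}\int_{\sigma'\in\Omega}h_{\sigma'}\,dx_1'\cdots dx_n'\ \le\ e^{C/\varepsilon}.$$
Off a $\nu_\sigma$-negligible event, $\int(\sigma u)_+\ge cR$ over every interval of length $R/10$. Then $h_{\sigma'}$ is negligible unless $\sigma'$ arises from $\sigma$ by moving each $x_i$ less than $R/10$. So $W\le(1+o(1))\prod_iW_i+o(1)$, where
$$W_i=\frac1\omega\int_{|x|<R/10}\exp\Big(-\frac1\varepsilon\int_{|z|<R/10}\big(\mathrm{sign}(z-x)\tilde u(z)\big)_-dz\Big)dx\le\text{poly}.$$
Here $\tilde u=\pm u(x_i+\cdot)$ is oriented to go from $-$ to $+$.

Outside an event of superpolynomially small probability, $|\tilde u(0)|\le\varepsilon^{0.46}$ and $\tilde u(z)=\tilde u(0)+kz+O(\varepsilon^{0.7})$ for $|z|\le\varepsilon^{0.45}$. For $|x|\le\varepsilon^{0.45}$, the integrand is then at most
$$(1+o(1))\exp\big(-k(x+\tilde u(0)/k)^2/2\varepsilon\big).$$
For larger $|x|$ it is at most $\exp(-c\varepsilon^{-0.1})$. By (4), $W_i\le1+o(1)$, which proves the first claim.

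The second follows from $\mu(W)\to1$ and $\mu((W-1)_+)\le\mu(W(W-1)_+)\to0$. ∎

## 5. Moving and deleting walls

For a bounded $F$ in the domain of $\mathcal E$, write $f(\sigma)=\nu_\sigma(F)$. Let $\nabla$ be the gradient in $(X_1,\dots,X_n)$.

We use Bismut's integration by parts formula. Let $e$ be bounded and adapted, and let $\eta$ solve $\eta'=b'(Y)\eta+\sqrt\varepsilon e$ with $\eta(0)=e_0$. Let $\chi$ be smooth on $[0,x]$, with $\chi(0)=1$ and $\chi(x)=0$. Differentiating Girsanov's formula for $Y+s\chi\eta$ at $s=0$ gives
$$\mathbb E_y\langle DG,\chi\eta\rangle=e_0\,\partial_y\mathbb E_yG+\mathbb E_y\Big[G\int_0^x(\chi e+\varepsilon^{-1/2}\chi'\eta)\,dB\Big].\tag{8}$$
The shift does not move $Y(x)$, so $G$ may depend measurably on this value.

**Lemma 4 (moving).** For every bounded vector field $v$ on $\Omega$,
$$\int_\Omega|v\cdot\nabla f|\,dm\le\|v\|_{L^2(m)}\,\mathcal E(F)^{1/2}+o(|||F|||).$$

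*Proof.* Since $(-y)_--y_-=y$, we have
$$\partial_{x_i}f=\mp\,\mathrm{Cov}_{\nu_\sigma}(F,u(x_i))/\varepsilon.$$
Condition $F$ on the windows $[x_i-R/3,x_i+R/3]$. By the Markov property, this commutes with derivatives in directions that vanish at the ends of the windows. Up to a negligible error, the windows are independent and have the law described in §4.

Integrate by parts in $y=u(x_i)$ using (5). Then apply (8) on both sides of the wall, with $e=0$ and with $\chi=1$ on $[0,R/6]$. The stochastic integral is negligible by Lemma 1(b). We obtain
$$|v\cdot\nabla f|\le(1+o(1))\,\ell\,\nu_\sigma(\|DF\|\,\Xi)+\text{negligible}\cdot\|F\|_\infty,\qquad \Xi^2=\sum_iv_i^2\|\eta_i\|^2.$$
Here $\eta_i(x_i\pm x)=\alpha(y)\chi(x)J^\pm(x)$, and $J^\pm$ is $J$ for the two halves of the window.

By Lemma 1, $\alpha(y)\to k$ and $J^\pm(x)\to\exp\int_0^xb_0'(q)=q'(x)/k$ in probability. The bounds on $\alpha$ and $J$ then give $\|\eta_i\|^2\to\int q'^2=S$ in every $L^s$, $s<\infty$. By Cauchy–Schwarz,
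$$\int_\Omega\nu_\sigma(\|DF\|\Xi)\,dm\le\Big(\int_\Omega\nu_\sigma(\|DF\|^2/W)\,dm\Big)^{1/2}\Big(\int_\Omega\nu_\sigma(W\Xi^2)\,dm\Big)^{1/2}.$$
The first factor equals $\mu(\|DF\|^2)^{1/2}$. By Lemma 3, the second is at most $\sqrt S\|v\|_{L^2(m)}+o(1)$. ∎

Let $\sigma^X$ denote $\sigma$ with its sign reversed on $[X,X+r)$.

**Lemma 5 (deleting).** We have
$$\int\!\!\int_0^{K-r}|f(\sigma^X)-f(\sigma)|\,dX\,m(d\sigma)+\int|f(\sigma^0)-f(\sigma)|\,m^\leftarrow(d\sigma)=o(|||F|||),$$
and likewise at the right end.

*Proof.* Let $|||F|||\le1$. In the first term, the *bulk case*, put $\Lambda=[\ell X-R,\ell X+2R]$. In the second, the *boundary case*, put $\Lambda=[0,2R]$.

Discarding a set of measure $o(1)$, we may assume that $\sigma,\sigma^X\in\Omega$ and that $\sigma$ has no wall within distance $R$ of $\Lambda$. By symmetry we take $\sigma=+1$ on $\Lambda$. In the boundary case we may also assume $a\le\sqrt\varepsilon$, since otherwise $m^\leftarrow(\sigma(0)=+1)\to0$.

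The field outside $\Lambda$ has the same law under $\nu_\sigma$ and $\nu_{\sigma^X}$, up to a factor $1+$ negligible. Condition on it, and let $y,z$ be its values at the ends of $\Lambda$. Apart from the boundary value $y=a$, these tend to $1$ in probability. Let $\mathbb W$ be the Feynman–Kac measure for $V-E$ on paths over $\Lambda$ from $y$ to $z$, divided by $\psi^*(y)\psi^*(z)$. Its mass is bounded, by (6). Put
$$\Gamma=\mathbb W\big(\|DF\|^2_{L^2(\Lambda)}\big).$$

*Step 1: chains of tubes.* For $\delta\le0.1$, let $\mathcal T_\delta(\gamma)$ be the convex set of paths that are uniformly $\delta$-close to $\gamma$ after clipping. All our profiles $\gamma$ will satisfy $|\gamma|\ge0.9$ outside a set of length at most $C$, with $C$ independent of $\delta$. Adding $(u-\gamma)^2$ to $V$ on this set makes the potential uniformly convex on the tube. The Bakry–Émery and Holley–Stroock criteria [BGL] give
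$$\int_{\mathcal T_\delta(\gamma)}(F-F_\gamma)^2\,d\mathbb W\le e^{C\delta^2/\varepsilon}\,\Gamma,\tag{9}$$
where $F_\gamma$ is the average of $F$ over the tube.

We will find a constant $B$, independent of $\delta$, with $B<3S$ in the bulk case and $B<2S$ in the boundary case. We will also find a chain of poly many profiles, consecutive ones $\delta/2$-close after clipping, with two properties.

1. Each profile satisfies $\mathbb W(\mathcal T_{\delta/2}(\gamma))\ge e^{-B/\varepsilon}$.
2. After removing mass $o(1)$, the conditioned measures $\nu_{\sigma^X}$ and $\nu_\sigma$ are carried by the first and last $\delta$-tube respectively, with density at most $e^{B/\varepsilon}$ relative to $\mathbb W$.

Compare averages over the intersections of consecutive tubes using (9). It follows that the two conditional means of $F$ differ by at most
$$o(1)+\text{poly}\cdot\big(e^{(B+C\delta^2)/\varepsilon}\,\Gamma\big)^{1/2}.\tag{10}$$

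To check property 1 we cut $\Lambda$ into pieces. On the bounded pieces where $\gamma$ makes a transition, Schilder's theorem gives the exponential cost $\int(\frac12\gamma'^2+V(\gamma))$. On the long pieces where $\gamma$ is close to $\pm1$, Lemma 1(b,c) shows that staying in the tube has no exponential cost.

*Step 2: the bulk chain.* Let $x_0$ be the midpoint of $\Lambda$. Take $\gamma_s(x)=q(|x-x_0|-s)$, with $s$ decreasing from $R/2$ to a large negative constant. Each profile has energy at most $2S$. The two densities in property 2 are at most $C\zeta^{-2}$. So $B=5S/2$ works.

*Step 3: the boundary chain.* Put $A=\sqrt{2V}$ and $v_\theta(y)=\sqrt{2V(y)+2\theta y_-}$ for $0<\theta\le1$. Let $\gamma_{s,\theta}$ start at $a$, solve $\gamma'=-b_0(-\gamma)$ on $[0,s]$, and solve $\gamma'=v_\theta(\gamma)$ afterwards.

The measure $\nu_\sigma$ concentrates at $\gamma_{0,1}$. The measure $\nu_{\sigma^0}$ concentrates within $\delta/2$ of $\gamma_{s,\theta}$, for a small fixed $\theta$ and a suitable $s=R-O(1)$. Starting from this profile, raise $\theta$ to $1$ and then lower $s$ to a small $s_0>0$. The clipped profiles $\gamma_{s_0,1}$ and $\gamma_{0,1}$ are $Cs_0$-close uniformly in $a$, so $s_0$ depends only on $\delta$.

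For $s\ge s_0$, the value $y_s=\gamma_{s,\theta}(s)$ is bounded uniformly in $a$. Using the diffusion $-Y$ on $[0,s]$, we see that this piece has weight at least $\psi^*(a)e^{(d(-y_s)-o(1))/\varepsilon}$. The cost of the tube is therefore at most
$$\int_{y_s}^1\Big(A+\frac{(v_\theta-A)^2}{2v_\theta}\Big)-d(-y_s)\le S+S',\qquad S':=\int_{-\infty}^0\frac{(v_1-A)^2}{2v_1}.$$
On each of $(-\infty,-1)$ and $(-1,0)$, substitute $t=A/\sqrt{2|y|}$. Since $|dt/dy|>\frac34\sqrt{|y|}$,
$$S'<2\cdot\frac{2\sqrt2}{3}\int_0^\infty\frac{(\sqrt{1+t^2}-t)^2}{\sqrt{1+t^2}}\,dt=S.$$

It remains to check property 2. The density of $\nu_{\sigma^0}$ is at most $C\psi^*(a)/(\psi(-a)\zeta)=e^{(S+o(1))/\varepsilon}$. The density of $\nu_\sigma$ is at most $Ce^{-\int_\Lambda u_-/\varepsilon}\psi^*(a)/\psi(a)$, which is bounded if $a\ge0$.

If $a<0$, let $x_*$ be the first zero of $Y$ started at $a$. Itô's formula and (5) give
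$$\varepsilon\log\frac{\psi(-a)}{\psi(a)}-\int_0^{x_*}Y_-=2\int_0^{x_*}\alpha(Y)^2dx+2\sqrt\varepsilon\int_0^{x_*}\alpha(Y)\,dB.$$
Since $\alpha$ is bounded, Lemma 1 shows that the right side equals
$$\int_a^0\frac{(b_0(y)+b_0(-y))^2}{2b_0(y)}\,dy+o(1)\le S+S'+o(1)$$
in probability, uniformly in $a$. So any $B\in(S+S',2S)$ works.

*Step 4: the size of $\Gamma$.* In the bulk case, $\int\mu(\Gamma)\,dX\le CR\ell^{-3}$. For small $\delta$, (10) therefore tends to $0$ in $\mu\otimes dX$-probability. By Lemma 3, it does so under the mixture of the $\nu_\sigma$ as well.

In the boundary case, let $\mu^\circ$ and $m^\circ$ correspond to the left boundary value $0$. By (6),
$$\mu^\circ(\Gamma)\le C\mu(\|DF\|^2)\le C\ell^{-2}.$$
We have $m^\leftarrow\le Cm^\circ$, and the $\nu_\sigma$-law outside $\Lambda$ depends on $a$ only through a factor $1+$ negligible. So Lemma 3 for $\mu^\circ$ gives the same conclusion.

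The difference of the conditional means is at most $2$, so the lemma follows. ∎

## 6. The limiting generator

For an antisymmetric Schwartz function $\Phi$ on $\mathbb R^j$, put
$$H_\Phi(\sigma)=\int_{z_1<\dots<z_j}\Phi(z)\,\sigma(z_1)\cdots\sigma(z_j)\,dz.$$
In this section, $H$ is either $M(\sigma)=\int_0^K\sigma$, or $H_\Phi$ with $\Phi$ supported in $(0,K)^j$. Its functional derivative $H'(\sigma;X)$ is bounded, and Lipschitz in $X$ and in $\sigma\in L^1$. Moreover $\partial_{X_i}H=2\sigma(X_i-)H'(\sigma;X_i)$. Put
$$e_H^2=\int|\nabla H|^2dm,\qquad \mathcal LH=\sum_i\partial_{X_i}^2H-\int\sigma(X)H'(\sigma;X)\,dX.$$
Then $\mathcal LM=-M$, and
$$\mathcal LH_\Phi=H_{(\Delta-j)\Phi}+H_{\mathcal B\Phi},\qquad \mathcal B\Phi(z)=\int(\partial_2-\partial_1)\Phi(x,x,z)\,dx,\tag{11}$$
with $\mathcal B\Phi=0$ for $j<2$. Indeed, $\Phi$ vanishes on the diagonals, so $\sum_i\partial_{X_i}^2H=\int\sigma\,\partial_X^2H'$. The jumps of the first derivative of the symmetrized kernel across the diagonals produce $H_{\mathcal B\Phi}$, because $\sigma^2=1$.

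Take $\kappa$ as in Lemma 1(d), and $\delta\le\delta_1$. Let $g$ be smooth, odd and nondecreasing, and equal to the sign function outside $(-\delta,\delta)$. Put
$$\mathsf s_u(X)=g(\kappa*u(\ell X))\,\mathbf 1_{[2r,K-2r]}(X),\qquad \hat H(u)=H(\mathsf s_u).$$

**Lemma 6.** Let $\kappa\to q'$ in $L^2$ and $\delta\to0$ sufficiently slowly. Then $\mathcal E(\hat H)\le e_H^2+o(1)$. Under $\nu_\sigma$, uniformly in $\sigma\in\Omega$, both $\mathsf s_u-\sigma$ and $u(\ell\,\cdot)-\sigma$ tend to $0$ in $L^1_{\rm loc}(0,K)$ in probability.

*Proof.* Fix $\kappa$ and $\delta$ first. The last claim follows from the description of $\nu_\sigma$ in §4. Next,
$$S\ell^2\|D\hat H\|^2=S\,\big\|\kappa*\big(\mathbf 1_{[2R,L-2R]}\,H'(\mathsf s_u;\cdot/\ell)\,g'(\kappa*u)\big)\big\|^2.\tag{12}$$
By Lemma 1(d), the part of $\{|\kappa*u|<\delta\}\cap[2R,L-2R]$ at distance at least $R/3$ from the walls has expected length $o(1)$ under $\nu_\sigma$. Near each wall, $u$ is close to a translate of $\pm q$. So, by Minkowski's inequality, (12) is at most
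$$S\|\kappa\|^2\Big(\int g'(\kappa*q)\Big)^2\sum_iH'(\sigma;X_i)^2+o(1)$$
in probability. As $\delta\to0$, the integral tends to $2/\langle\kappa,q'\rangle$. As $\kappa\to q'$, the whole prefactor then tends to $4$. By Lemma 3, it remains to show that (12) is uniformly integrable under $\mu$.

On $[R,L-R]$ we have $\mu\le C\mu_\infty$, by Lemma 2. The quantity (12) is at most $C(N_0+N_1)$, where:

* $N_0$ counts the unit intervals in $[R,L-R]$ that contain a zero of $u$;
* $N_1$ is the length of the set where $|\kappa*u|<\delta$ and $u$ has no zero within distance $n_0$.

On $[0,\infty)$ we have $V=U$ and $\varphi_0\le C\psi$. So Lemma 1(d) gives $\mu_\infty(N_1)\to0$.

Under $\mu_\infty$ the drift points outward near $0$. After a zero, the path therefore reaches $\pm\sqrt\varepsilon$ within unit length with probability at least $c$. The function $h=\varphi_1/\varphi_0$ is an eigenfunction of the diffusion killed at $0$. So from $\pm\sqrt\varepsilon$ the path avoids $0$ over length $L$ with probability at least
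$$e^{-(E_1-E_0)L/\varepsilon}\,h(\sqrt\varepsilon)/\|h\|_\infty\ge c,$$
by Lemma 2. Hence $N_0$ has uniformly geometric tails. ∎

**Proposition 7.** Uniformly in $a$, $a'$ and $F$, we have $\mathcal E(F,\hat H)=\mathcal A_H(f)+o(|||F|||)$, where
$$\mathcal A_H(f)=-\int f\,\mathcal LH\,dm+\int f\,\sigma(0)H'(\sigma;0)\,dm^\leftarrow+\int f\,\sigma(K)H'(\sigma;K)\,dm^\rightarrow.$$

*Proof.* The set $\Omega$ is a union of simplices. Apply the divergence theorem to $\int_\Omega\nabla f\cdot\nabla H\,dm$.

A point of a face $X_{i+1}-X_i=r$ has the form $\sigma^X$. The outward flux there is
$$(\partial_{X_i}-\partial_{X_{i+1}})H=4\sigma(X)H'(\sigma;X)+o(1),$$
and the two extra walls carry weight $\frac14$. On a face $X_1=r$, the flux is $2\sigma(0)H'(\sigma;0)+o(1)$ and the weight is $\frac12m^\leftarrow(d\sigma)$. The right end is symmetric.

By Lemma 5, we may replace $f(\sigma^X)$ by $f(\sigma)$ on all faces. Hence $\int_\Omega\nabla f\cdot\nabla H\,dm=\mathcal A_H(f)+o(|||F|||)$. Lemma 4 now gives
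$$2\mathcal A_H(f)\le e_H^2+\mathcal E(F)+o(|||F|||).\tag{13}$$

The same integration by parts with $r=0$ gives $\mathcal A_H(H)=e_H^2$. Also $\nu_\sigma(\hat H)=H(\sigma)+o(1)$ on $\Omega$. Apply (13) to $\hat H+sF$, where $|||F|||\le1$ and $|s|\le1$. By Lemma 6,
$$2s\,\mathcal A_H(f)\le2s\,\mathcal E(F,\hat H)+s^2+o(1).$$
Let $\varepsilon\to0$, and then let $s\to0$ from both sides. ∎

## 7. Proof of Theorem 1

### Step 1: initial laws with bounded density

Formula (2) defines a semigroup $Q_T$ on the unit ball $\mathcal X$ of $L^\infty(\mathbb R)$, with the weak* topology. The $H_\Phi$, together with the constants, span a dense subspace of $C(\mathcal X)$.

The $j$-point moment in (2) solves $\partial_TC_j=(\Delta-j)C_j$ on $\{z_1<\dots<z_j\}$, with boundary values $C_{j-2}$. By Green's formula, the generator of $Q_T$ acts on $H_\Phi$ by the right side of (11). So $Q_TH_\Phi=\sum_iH_{\Phi_i(T)}$, where the $\Phi_i(T)$ are antisymmetric Schwartz functions solving the finite triangular system
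$$\partial_T\Phi_i=(\Delta-i)\Phi_i+\mathcal B\Phi_{i+2}.$$

Let $v$ solve (1) on $[-K\ell,K\ell]$ with Dirichlet data. Suppose its initial law is within $o(1)$ in total variation of a law with density at most $C$ relative to $\mu$. Write $\mathsf s_T=\mathsf s_{v(\tau T)}$. Let $G$, with $|G|\le1$, depend on the path up to time $\tau T_0$.

By reversibility, $\mathbb E[G\,H(\mathsf s_{T_0+T})]=\mu(\hat H\,P_{\tau T}F_0)+o(1)$ for some $F_0$ with $|F_0|\le C$. The derivative of the main term in $T$ is $-\mathcal E(P_{\tau T}F_0,\hat H)$, and $\mathcal E(P_{\tau T}F_0)\le C/T$. For $\Phi$ supported in $(-K,K)^j$, Proposition 7, Lemmas 3 and 6, and dominated convergence give
$$\mathbb E\Big[G\Big(H_\Phi(\mathsf s_{T_0+T})-H_\Phi(\mathsf s_{T_0})-\int_0^T\mathcal LH_\Phi(\mathsf s_{T_0+t})\,dt\Big)\Big]\to0.$$

By Riemann sums, this extends to kernels depending smoothly on time. Apply it to $Q_{T-t}H_\Phi$, with each variable smoothly cut off to $(-K,K)$. For every antisymmetric Schwartz $\Phi$, we get
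$$\limsup_{\varepsilon\to0}\big|\mathbb E\big[G\big(H_\Phi(\mathsf s_{T_0+T})-Q_TH_\Phi(\mathsf s_{T_0})\big)\big]\big|\le\eta_K.\tag{14}$$
Here $\eta_K$ is the cutoff error. It depends only on $\Phi$, $T$ and $K$, and tends to $0$ as $K\to\infty$.

### Step 2: stability of a phase

Fix $\kappa$ and $\delta_1$ as in Lemma 1(d). Take constants $0<h\ll\delta\ll\delta_1$. Let $\chi$ be smooth and nonincreasing, equal to $1$ below $-2\delta$ and to $0$ above $-\delta$. Define $U_*$ by
$$U_*'=V'+h-\chi,\qquad \min U_*=0.$$
It has a unique global minimum, at a point $y_*<1$.

Let $z$ be the stationary solution on $\mathbb R$ with potential $U_*$. Since $U_*'\ge U'$, the FKG inequality shows that $z(0)$ is stochastically below stationary $Y$. Let $\Lambda$ be a window of length $\varepsilon^{-3}$.

**Claim.** With probability $1-o(1/\ell)$, both of the following hold.

1. On $[0,R]\times\Lambda$, we have $-\delta\le z\le3$ and $\kappa*z\ge\delta_1$.
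2. On the middle half of $\Lambda$, we have $z\ge0.9$ at all times in $[0,R]$ outside a set of measure $R/4$.

*Proof.* At a fixed time, $z$ has the rate function of Lemma 1(d), with $U_*$ in place of $U$. Each of the events $z\le-\delta/2$, $z\ge2.9$ and $\kappa*z\le2\delta_1$ at a given point has cost strictly greater than $S$. For the first, the cost tends to $2\int_{-\delta/2}^1\sqrt{2V}>S$ as $h\to0$. For the second, it tends to $2d(2.9)>S$. For the third, use Lemma 1(d) and the fact that $U_*\to U$ locally uniformly as $h,\delta\to0$. A union bound over a grid of mesh $\varepsilon$, together with (T4), proves part 1.

Split time into slabs of a large fixed length $t_1=t_1(\delta_1)$. Let $\mathcal N$ be the stochastic convolution restarted at the beginning of each slab. Call a slab *quiet* if $|\mathcal N|\le\delta$ on $\Lambda$ during that slab. Slabs are quiet independently, each with probability $1-o(1)$. So, off a negligible event, at least nine tenths of them are quiet.

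On a quiet slab, given part 1, the function $w=z-\mathcal N$ satisfies $-2\delta\le w\le4$ and
$$\partial_tw\ge w''+w-w^3-C\delta.$$
At the start of the slab, $\kappa*w\ge\delta_1$. Comparison with the linear heat equation gives $w\ge c\delta_1-C\delta$ after unit time, away from the ends of $\Lambda$. Comparison with $y'=y-y^3-C\delta$ then gives $z\ge0.9$ on the middle half of $\Lambda$ during the last nine tenths of the slab. This proves part 2. ∎

By part 1, $z$ is a subsolution of (1) on $\Lambda$. Suppose a solution $v$ with the same noise satisfies $v(0)\ge z(0)$ on $\Lambda$. By (T2) and the Gaussian decay of the heat kernel, $(z-v)_+$ is negligible on the middle half of $\Lambda$ up to time $R$. Hence
$$v\ge0.85\ \text{ on the middle half of }\Lambda,\text{ for three quarters of the times in }[0,R].\tag{15}$$
The same holds if $v$ is defined only on part of $\Lambda$ and has a boundary value at least $3$ there.

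### Step 3: comparison

Assume (a). Fix $K$ and a small $\eta>0$, and put $\mathcal P=\{\sigma_0=1\}\cup\{\pm K\}$. Let $\mathcal S$ be the set of $\sigma\in\Omega$ that equal $+1$ within distance $\eta$ of $\mathcal P$ and $-1$ beyond distance $2\eta$.

Let $v$ solve (1) on $[-K\ell,K\ell]$, with the same noise as $u$, boundary values $1/\varepsilon$, and initial law $\int\nu_\sigma\,m(d\sigma\,|\,\mathcal S)$. Since $m(\mathcal S)\ge c$, Lemma 3 shows that Step 1 applies to $v$. By (T4), with probability $1-o(1)$ we have $|u(t,\pm K\ell)|\le1/\varepsilon$ for all $t\le\tau T_j$.

Center $\Lambda$ at an integer point $x$ of the box. There are two cases.

* If $\mathrm{dist}(x/\ell,\mathcal P)\le\eta/2$, then by §4 we can couple so that $v(0)\ge z(0)$ on $\Lambda$, except with probability $o(1/\ell)$. So (15) holds for $v$ with probability $1-o(1/\ell)$.
* Otherwise $-u(0)\ge1-o(1)$ on $\Lambda$. Since $y_*<1$, we have $z(0)\le-u(0)$ on $\Lambda$ with probability at least $\frac12$. Condition on this event and drive $z$ by $-\xi$. Then (15) holds for $-u$ with probability $1-o(1/\ell)$.

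The function $w=(u-v)_+$ vanishes at the ends of the box, is bounded for $t\ge1$, and satisfies
$$\partial_tw\le w''-(u^2+uv+v^2-1)\,w.$$
The coefficient in parentheses is always at least $-1$. Where $w>0$, it is at least $1$ if $v\ge0.85$ or $u\le-0.85$. So in both cases $w(R,\cdot)$ is negligible within distance $1$ of $x$. By a union bound, it is negligible on the whole box with probability $1-o(1)$.

Let $v^+$ be the solution in the box restarted at time $R$ from $\max(u,v)$. With probability $1-o(1)$, we have $u\le v^+$ on $[R,\tau T_j]$. By (T3), the laws of $v^+$ and $v$ after time $R+1$ are $o(1)$-close in total variation. Construct $v^-\le u$ symmetrically.

Let $\varepsilon\to0$, then $\eta\to0$, and then $K\to\infty$. By (14) and induction on the number of times, the finite-dimensional laws of both rescaled fields $v^\pm$ converge to those of $(\sigma_T)$. By Lemmas 3 and 6, at each fixed time they are close in $L^1_{\rm loc}$ to spin configurations with a tight number of walls.

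The two fields are ordered and have the same limit law, so their $L^1_{\rm loc}$ distance tends to $0$ in probability in this iterated limit. This gives tightness and convergence for $u$.

Under (b), condition on $u(0,\pm K\ell)$. By Lemma 3, we may sample $u(0)$ in the box from $\nu_{\sigma_0}$, up to probability $o(1)$. By Lemma 2, the law of $\sigma_0$ converges in total variation to the equilibrium law on $[-K,K]$. Now repeat the argument for each $\sigma_0$. In the second case above, use the coupling from the first case for $-u(0)$. ∎

## 8. Proof of Theorem 2

We return to the box $[0,K\ell]$. Write $\nu_+$ for $\nu_\sigma$ with $\sigma\equiv1$. Let $P_t^+$ be the corresponding semigroup, whose potential is $U$.

**Lemma 8.** Let $t_*=3\ell^{3/2}$. For increasing $F$ with $|F|\le1$, we have $\sup P_{t_*}^+F\le\nu_+(F)+o(1)$, uniformly in $F$.

*Proof.* Let $g$ be a probability density relative to $\nu_+$, with entropy at most $CL/\varepsilon$. Put $I(g)=\nu_+(\|Dg\|^2/g)$. We first show that
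$$\Big|\nu_+\Big((g-1)\int_0^Lu\Big)\Big|\le\text{poly}\cdot\sqrt{L\,I(g)}+\text{negligible}.\tag{16}$$

On $[0,3L/4]$, the measure $\nu_+$ is the law of $Y$ started at $a$, up to a factor $1+$ negligible. Since $b'\le-c\varepsilon$, the Clark–Ocone formula gives
$$\int_0^{L/2}(Y-\mathbb EY)=\int_0^{L/2}e\,dB,\qquad 0\le e\le\text{poly}.$$
Apply (8) to the conditional expectation of $g$ given $u|_{[0,3L/4]}$, with $e_0=0$ and with $\chi=1$ on $[0,5L/8]$. We have $\eta\le$ poly everywhere, and $\eta$ is negligible on the support of $\chi'$. The error terms are negligible by the entropy inequality, because the stochastic integrals are sub-Gaussian. The right half of the box is treated in the same way. This proves (16).

Let $v$ be a stationary solution for $P^+$. Let $u$ start from $\max(u_0,v(0))$, with $u_0$ arbitrary, and use the same noise. Put $\Delta_t=\mathbb E\int(u-v)(t)$.

For $t\ge1$ we have $0\le u-v\le C$. So by (T3), the law of $u(t+1)$ has entropy at most $C\Delta_t/\varepsilon$. Entropy dissipates at rate $\varepsilon I$. Hence, within a further time $\ell^{3/2}$, there is a time $s$ at which $I\le\text{poly}\cdot\Delta_t\,\ell^{-3/2}$. By (16),
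$$\Delta_s\le\text{poly}\cdot(\ell^{-1/2}\Delta_t)^{1/2}+\text{negligible}.$$
Starting from $\Delta_1\le C\ell$, two such steps give $\Delta_s\le\text{poly}\cdot\ell^{-1/8}$. So the entropy at time $t_*$ tends to $0$. Pinsker's inequality and monotonicity finish the proof. ∎

**Proposition 9.** For each $K$, the spectral gap of $\mathcal E$ in the box is at least $1-o(1)$, uniformly in $a,a'\in\mathbb R$.

*Proof.* Suppose that along some sequence the gap $\lambda$ tends to a limit smaller than $1$. Put $\theta_\pm=\psi(\pm a)/\psi^*(a)$, and define $\theta_\pm'$ likewise from $a'$. We may assume that these numbers converge. Then $m$ converges in total variation to some $m_*$.

Bounded increasing functions span a dense subspace of $L^2(\mu)$. For a suitable one $G$, the limit of $e^{\lambda T}P_{\tau T}(G-\mu G)$ as $T\to\infty$ is a nonzero increasing eigenfunction $F$. It is bounded, by (T3). Normalize it so that $\|F\|_\infty=1$. Then $\mu F=0$ and $\mathcal E(F)\le1$.

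Since $t_*=o(\tau)$, comparison and Lemma 8 give
$$F=e^{\lambda t_*/\tau}P_{t_*}F\le e^{\lambda t_*/\tau}P^+_{t_*}F\le\nu_+(F)+o(1).$$
We will show that $\nu_+(F)\to0$. Together with the symmetric bound for $-F$, this contradicts $\|F\|_\infty=1$.

*Step 1: averages of $f$.* By FKG, $f$ is increasing in $\sigma$. By Lemma 3, $\int f\,dm\to0$. Let $e_\pm$ be the means of $f$ under $m$ given $\sigma(0)=\pm1$, and let $e'_\pm$ be its means given $\sigma(K)=\pm1$. Proposition 7 with $H=M$ gives
$$(1-\lambda)\int fM\,dm+c_+e_+-c_-e_-+c_+'e_+'-c_-'e_-'=o(1),$$
where $c_\pm\asymp\theta_\mp$ and $c'_\pm\asymp\theta'_\mp$.

The measure $m$ is a ferromagnetic Ising chain and satisfies FKG. So each of the five terms is at least $-o(1)$, and therefore each tends to $0$. In particular $\mathrm{Cov}_m(f,M)\to0$. Also $e'_+\to0$: either $c_+'\ge c$, or $\theta_-'\to0$ and $e_+'=\int f\,dm+o(1)$.

For every $H_\Phi$, the functions $CM\pm H_\Phi$ are increasing if $C$ is large. By FKG, $\mathrm{Cov}_m(f,H_\Phi)\to0$. Thus $f\to0$ weakly in $L^2(m_*)$.

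Let $m^+=m(\,\cdot\,|\,\sigma(K)=1)$, which also converges in total variation. For almost every $\sigma$ under its limit, the set $\{\sigma'\le\sigma\}$ has positive $m_*$-measure: shrink the plus intervals of $\sigma$, and add a wall near $K$ if necessary. By monotonicity, $\liminf f(\sigma)\ge0$. Since $e'_+\to0$, we conclude that
$$f\to0\quad\text{in }L^1(m^+).\tag{17}$$
If $\theta_+\ge c$, the configuration $\sigma\equiv1$ has $m^+$-mass at least $c$, and we are done. So assume that $\theta_-\to1$.

*Step 2: removing the last wall.* Let $\mu'$ be the Gibbs measure with potential $V$ on the left half of the box and $U$ on the right half. Let $P'_t$ be its semigroup. Let $m'\le Cm^+$ be $m$ conditioned on $\sigma=1$ on $[K/2,K]$.

By (6), the law of the right half under $\mu'$ has density at least $1-o(1)$ relative to its law under $\nu_+$. Under $\nu_\sigma$, for $\sigma$ equal to $1$ on $[K/2-r,K]$, this density is $1+$ negligible. Given the right half, the left half is a Dirichlet box. We may therefore apply Lemmas 3–5 to the left half and integrate over the right half.

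Lemma 3 shows that $\mu'$ is $o(1)$-close to $\int\nu_\sigma\,dm'$. So $\mu'(F)\to0$, by (17).

Put $G=P'_\tau F$ and $g(\sigma)=\nu_\sigma(G)$. Then $|G|\le1$, and the rescaled Dirichlet energy of $G$ under $\mu'$ is at most $1$. By comparison, $G-e^{-\lambda}F\ge0$. The $\mu'$-mean of this function is $(1-e^{-\lambda})\mu'(F)\to0$. With (17), this gives $g\to0$ in $L^1(m')$.

Let $\sigma_{(X)}$ have a single wall, from $-$ to $+$, at $X<K/2$. These configurations have $m'$-density at least $c$. Lemma 4 gives
$$\int_r^\eta|\partial_Xg(\sigma_{(X)})|\,dX\le C\sqrt\eta+o(1),$$
and Lemma 5 gives $\nu_+(G)-g(\sigma_{(r)})\to0$. Letting $\varepsilon\to0$ and then $\eta\to0$, we obtain $\nu_+(G)\to0$.

Finally, $0=\mu(F)\le\nu_+(F)\le e^\lambda\nu_+(G)\to0$. ∎

### Lower bound on the line

Fix an integer $n$ and a large $K$. For $0\le j<n$, let $\Pi_j$ be conditional expectation under $\mu_\infty$ given the values $u(iK\ell)$ with $i\equiv j \pmod n$. Given these values, $\mu_\infty$ is a product of box measures. By Proposition 9 and tensorization,
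$$\|F-\Pi_jF\|_2^2\le(1+o(1))\,\mathcal E(F).\tag{18}$$

For $i\ne j$, the two grids interlace, and the values on them form a Markov chain. By Lemma 2, its transition densities relative to $\varphi_0^2\,dy$ are within $2e^{-K}$ of $1$ for small $\varepsilon$. Given the values on one grid, those on the other are independent. Changing one conditioning value changes the laws of only its two neighbours, by at most $Ce^{-K}$ in total variation, with $C$ absolute.

As in Dobrushin's argument, each alternate application of $\Pi_i$ and $\Pi_j$ therefore contracts the sum of single-site oscillations by a factor $Ce^{-K}$. By the spectral theorem, $\|\Pi_i\Pi_j\|\le Ce^{-K}$ on mean-zero functions. Hence $\|\sum_j\Pi_j\|\le1+Cne^{-K}$ on these functions.

Averaging (18) over $j$ gives
$$\big(1-1/n-Ce^{-K}\big)\,\mathrm{Var}_{\mu_\infty}F\le(1+o(1))\,\mathcal E(F).$$
Since $n$ and $K$ are arbitrary, $\liminf\tau\lambda_\varepsilon\ge1$.

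### Upper bound on the line

Take $H(\sigma)=\int\phi\sigma$ with $\phi\in C_c^\infty$. Apply Lemmas 3 and 6 in a box containing the support of $\phi$, and average over the boundary values. The walls then become Poisson with intensity $\frac12$, so
$$\limsup\mathcal E(\hat H)\le2\int\phi^2,\qquad \mathrm{Var}_{\mu_\infty}\hat H\to\iint\phi(X)\phi(X')\,e^{-|X-X'|}\,dX\,dX'.$$
The ratio of these limits tends to $1$ as $\phi$ is dilated. Thus $\tau\lambda_\varepsilon\to1$, which is Theorem 2. ∎

## References

[Ba] F. Barret, Sharp asymptotics of metastable transition times for one dimensional SPDEs, *Ann. IHP Probab. Stat.* 51 (2015).

[BBD] L. Bertini, P. Buttà, G. Di Gesù, Asymptotics of the $\phi^4_1$ measure in the sharp interface limit, *Arch. Ration. Mech. Anal.* 249 (2025).

[BBDP] S. Brassesco, P. Buttà, A. De Masi, E. Presutti, Interface fluctuations and couplings in the $d=1$ Ginzburg–Landau equation with noise, *J. Theoret. Probab.* 11 (1998).

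[BD] M. Brooks, G. Di Gesù, Eyring–Kramers asymptotics for infinite-dimensional stochastic gradient systems, arXiv:2606.16083.

[BDP] S. Brassesco, A. De Masi, E. Presutti, Brownian fluctuations of the interface in the $D=1$ Ginzburg–Landau equation with noise, *Ann. IHP Probab. Stat.* 31 (1995).

[BG] N. Berglund, B. Gentz, Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond, *Electron. J. Probab.* 18 (2013).

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[DS] M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge, 1999.

[DZ] G. Da Prato, J. Zabczyk, *Ergodicity for Infinite Dimensional Systems*, Cambridge, 1996.

[FINR] L. R. G. Fontes, M. Isopi, C. M. Newman, K. Ravishankar, Coarsening, nucleation, and the marked Brownian web, *Ann. IHP Probab. Stat.* 42 (2006).

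[FKV] I. Fatkullin, G. Kovačič, E. Vanden-Eijnden, Reduced dynamics of stochastically perturbed gradient flows, *Commun. Math. Sci.* 8 (2010).

[Fu] T. Funaki, The scaling limit for a stochastic PDE and the separation of phases, *Probab. Theory Related Fields* 102 (1995).

[FV] I. Fatkullin, E. Vanden-Eijnden, Coarsening by diffusion-annihilation in a bistable system driven by noise, preprint, 2003.

[HL] S. Habib, G. Lythe, Dynamics of kinks: nucleation, diffusion and annihilation, *Phys. Rev. Lett.* 84 (2000).

[KKL] M. Katsoulakis, G. Kossioris, O. Lakkis, Noise regularization and computations for the 1-dimensional stochastic Allen–Cahn problem, arXiv:1111.6312.

[KR] H. Kawabi, M. Röckner, Essential self-adjointness of Dirichlet operators on a path space with Gibbs measures via an SPDE approach, *J. Funct. Anal.* 242 (2007).

[MW] A. Moinat, H. Weber, Local bounds for stochastic reaction diffusion equations, *Electron. J. Probab.* 25 (2020).

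[OWW] F. Otto, H. Weber, M. Westdickenberg, Invariant measure of the stochastic Allen–Cahn equation: the regime of small noise and large system size, arXiv:1301.0408.

[RW] M. Röckner, F.-Y. Wang, Supercontractivity and ultracontractivity for (non-symmetric) diffusion semigroups on manifolds, *Forum Math.* 15 (2003).

[Wa] F.-Y. Wang, *Harnack Inequalities for Stochastic Partial Differential Equations*, Springer, 2013.

[We] S. Weber, *The sharp interface limit of the stochastic Allen–Cahn equation*, PhD thesis, Warwick, 2014.

[XZZ] W. Xu, W. Zhao, S. Zhou, Interface fluctuations for 1D stochastic Allen–Cahn equation revisited, arXiv:2402.19070.
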